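# A smooth isotropic medium for which every complex number is a transmission eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known discreteness theorems for interior transmission eigenvalues of a real isotropic medium assume a sign condition on the contrast near the boundary. We show that discreteness can fail completely without such a condition. In every dimension $d\ge2$ there is a real, smooth, arbitrarily small contrast on the unit ball for which every complex number is a transmission eigenvalue. We also prove that discreteness does hold when the contrast changes sign transversally along the boundary, and hence for an open dense set of smooth contrasts. Finally, the non-scattering wave numbers of a smooth medium can be dense in $(0,\infty)$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\geq2$, be bounded and open, let $q\in L^\infty(\Omega)$ be real, and fix $\nu\in\{0,1\}$. A number $\lambda\in\mathbb C$ is a *transmission eigenvalue* if there is a nonzero pair $(v,w)\in L^2(\Omega)^2$ with
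$$(\Delta+\lambda+\lambda^\nu q)v=0,\qquad(\Delta+\lambda)w=0,\qquad v-w\in H^2_0(\Omega).\tag{1}$$
For $\nu=1$ this is the acoustic problem with refractive index $n=1+q$. For $\nu=0$ it is the Schrödinger problem with potential $-q$. The linear sampling and factorization methods are justified at energies that are not transmission eigenvalues, so one wants to know that the eigenvalues form a small set.

### Previous results

Colton, Kirsch and Päivärinta [4] proved discreteness for contrasts of one sign. Sylvester [14] showed that it suffices to have $q\ge c>0$ or $q\le-c<0$ near $\partial\Omega$; see also [10, 11]. Contrasts of one sign that degenerate at the boundary are treated in [13]. Higher-order operators were considered in [8], and García, Vesalainen and Zubeldia [6] extended Sylvester's theorem to them.

The 2026 survey of Cakoni and Vogelius [2, §2.2] lists Sylvester's condition as the state of the art for discreteness. It calls understanding the spectrum without conditions on the contrast a long-standing open problem. It is known that sign changes on the boundary can destroy the Fredholm property [1, 3]. The examples I know in which all energies are eigenvalues are either anisotropic media, such as those obtained by a change of variables, or point interactions [7].

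### New results

Let $B$ be the open unit ball.

**Theorem A.** *Let $d\ge2$ and $\nu\in\{0,1\}$. There is a real $q\in C^\infty(\mathbb R^d)$, $q\not\equiv0$, supported in $\overline B$, such that every $\lambda\in\mathbb C$ is a transmission eigenvalue in $\Omega=B$. The eigenfunctions can be chosen entire in $\lambda$, and $q$ can be chosen arbitrarily small in $C^\infty$.*

The contrast in Theorem A is flat at the boundary. Nondegenerate sign changes are harmless, and we prove this for the operators considered in [6]. Let $P$ be a formally self-adjoint elliptic operator of order $m\geq2$ with constant coefficients, bounded from below. In (1), replace $\Delta$ by $-P$ and $H_0^2$ by $H_0^m$.

**Theorem B.** *Let $q\in L^\infty(\Omega)$ be real, with $\operatorname{ess\,inf}(1+q)>0$ if $\nu=1$. Suppose $q$ agrees near $\partial\Omega$ with a $C^1$ function on $\mathbb R^d$. Suppose that at each point of $\partial\Omega$ where this function vanishes, $\Omega$ is locally a $C^\infty$ domain and the tangential gradient of $q$ is nonzero. Then the transmission eigenvalues have no accumulation point in $\mathbb C$, and the nonzero ones have finite-dimensional eigenspaces.*

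On a smooth domain the hypothesis says that $0$ is a regular value of $q|_{\partial\Omega}$. By Sard's theorem it holds on an open dense subset of the admissible contrasts in $C^k(\overline\Omega)$, $1\le k\le\infty$.

**Theorem C.** *Let $P=-\Delta$ and $\nu\in\{0,1\}$, and let $k_1,k_2,\dots$ be any positive numbers. There is a real radial $q\in C^\infty(\mathbb R^d)$, $q\not\equiv0$, supported in $\overline B$ and with $|q|\le\frac12$, such that at each wave number $k_j$ some nonzero Herglotz wave is not scattered.*

I do not claim that the functions $w$ in Theorem A extend beyond $B$. Whether every wave number can be non-scattering is not decided here.

## 2. Proof of Theorem A

The idea is as follows. For small $q$, the number $\lambda$ is approximately an eigenvalue when the form $\int qww'$ on Helmholtz solutions has a kernel. We take a radial $q_0$ for which this diagonal form vanishes at $\lambda=0$ on a lacunary set of spherical harmonics. On that set it is approximately $-\lambda\Theta$, with $\Theta$ indefinite. A much smaller non-radial term $\tilde q$ adds a prescribed symmetric matrix $X$. Since $\Theta$ is indefinite, $\Theta^{-1}X$ can contain a weighted backward shift. Like the annihilation operator, this shift has an eigenvector $\sum c_j\lambda^jx_j$ for every $\lambda$. A fixed point argument then makes all Taylor coefficients of the Cauchy data vanish exactly.

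### 2.1 Notation

All functions depend only on $r=|x|$ and the angle $\theta$ to a fixed axis. Put $t=\log(1/r)$ and $\kappa=(d-2)/2$. Normalize the measure on $\mathbb S=\partial B$ to be $\sin^{2\kappa}\theta\,d\theta$, and the measure on $B$ accordingly. Write $\|\cdot\|$ for the norm of $L^2(B)$ and $\langle\cdot,\cdot\rangle$ for its *bilinear* pairing.

Let $Y_l$ be the real orthonormal zonal harmonics. Let $\Pi_{\le K}$ and $\Pi_{>K}$ be the projections onto the indicated angular degrees. For $\phi=\sum\phi_lY_l$ put $|\phi|_1=\sum|\phi_l|$. The harmonic functions $e_l=\sqrt{2l+d}\,r^lY_l$ are orthonormal in $L^2(B)$. With $(x)_k=x(x+1)\cdots(x+k-1)$, define
$$W_ke_l=\frac{(-r^2/4)^k}{k!\,(l+d/2)_k}\,e_l .$$
Then $\Delta W_k=-W_{k-1}$. For $\tau\geq0$ put
$$\|g\|_\tau^2=\int_0^1r^{-2\tau}\|g(r\,\cdot)\|^2_{L^2(\mathbb S)}\frac{dr}r .$$
These norms increase with $\tau$ and dominate $\|\cdot\|$. If $f$ is harmonic with degrees $>K$, direct integration gives
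$$\|W_kf\|_{\tau+2k}\le C\|f\|/(K+1)_k\qquad(\tau\le7K/8).\tag{2}$$

The construction has a small parameter $\eta\in(0,1]$ and a large integer $J$, which is chosen last. **All constants are independent of $\eta$, $J$, the unknown $\rho$ introduced below, and the running indices.** We write $A\lessapprox A'$ if $A\le C_\epsilon\Lambda^\epsilon A'$ for every $\epsilon>0$. Here $\Lambda$ is the largest scale occurring on the right side: $K$, $|z|$, $1/t$, a degree, or the scale $K_j$ attached below to an index $j$.

For $\operatorname{Re}z\ge0$ and $K>0$ set
$$\omega(z)=\eta\exp\Big(-\log(z+100)\sqrt{\log\log(z+100)}\Big),\qquad a(K)=K^{-2}\omega(K).$$
The exponent $-K\omega'(K)/\omega(K)$ tends to infinity and is $O(\sqrt{\log\log K})$. Hence $\omega$ decays faster than any power, and $\omega(K)\lessapprox\omega(MK)$ for fixed $M$. Differentiating in the variable $\log(z+100)$ also gives $|\omega(z)|\lessapprox\omega(|z|)$. For fixed $c>0$ and $p\in\mathbb R$,
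$$\sup_{0<t\le2}t^{-p}\omega(1/t)e^{-cKt}\lessapprox K^p\omega(K).\tag{3}$$
For $t\le1/K$ this holds because $K^p\omega(K)$ eventually decreases. For $t=x/K$ with $x\ge1$, the ratio of the two sides is at most $x^se^{-cx}\le(s/c)^s\lessapprox1$, where $s=O(\sqrt{\log\log K})$.

### 2.2 Three tools

**Lemma 1.** *Let $p\in\{0,2\}$, and let $H$ be holomorphic in $\operatorname{Re}z>0$ with $|H(z)|\lessapprox|z|^{-p}$ for $\operatorname{Re}z\ge\frac12$. There is a smooth radial $Q_H$, supported in $\frac14\le r\le1$, with*
$$|\partial^\gamma Q_H|\lessapprox t^{p-|\gamma|}\omega(1/t)\ \text{ for each }\gamma,\qquad\langle Q_He_l,e_l\rangle=\omega(l)H(l)+O(\eta4^{-l})\quad(l\ge2).$$
*It depends linearly on $H$, and it is real if $H$ is real on the real axis.*

*Proof.* Put
$$Q=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma}\frac{\omega(z)H(z)}{z+d/2}\,e^{(2z+d)t}\,dz .$$
This is smooth in $t$, independent of $\sigma\geq\frac12$, and zero for $t\le0$. Laplace inversion gives $(2l+d)\int_0^1Qr^{2l+d-1}dr=\omega(l)H(l)$. The choice $\sigma=1/t$ gives the derivative bounds for $t\le2$. The choice $\sigma=1$ gives $|Q|\le C\eta r^{-2-d}$. Now multiply $Q$ by a fixed cutoff that vanishes for $r\le\frac14$ and equals $1$ for $r\ge\frac12$. ∎

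**Lemma 2.** *There are $L\in16\mathbb N$ and $C$ with the following property. For all large $N\in4\mathbb N$ and all $l\le N/L$ there is a real zonal $b_{N,l}$, with degrees in $[N/4,4N]$, such that*
$$\|b_{N,l}\|_\infty\le C,\qquad\Pi_{\le N/L}(b_{N,l}Y_N)=Y_l .$$

*Proof.* The functions $\varphi_l=\sin^\kappa\theta\,Y_l$ are uniformly bounded, and
$$\varphi_N=\sqrt{2/\pi}\,\cos\big((N+\kappa)\theta-\kappa\pi/2\big)+O\big(1/(N\sin\theta)\big)$$
by [15, Theorems 7.32.2 and 8.21.13]. So $[0,\pi]$ can be divided into intervals $I$ of length at most $C/N$, on each of which $|\varphi_N|$ has mean at least $c>0$.

Let $T=p(\cos\theta)\sin^{2\kappa}\theta$, where $p$ is a polynomial of degree $\le2N/L$. Then
$$\int_I|T\varphi_N|\ge c|I|\min_I|T|\ge c\int_I|T|-c|I|\int_I|T'| .$$
Bernstein's inequality gives $\int_0^\pi|T'|\le(2N/L+d)\int_0^\pi|T|$. For large $L$ and $N$ we obtain $\int_0^\pi|T|\le C\int_0^\pi|T\varphi_N|$. By the Hahn–Banach theorem there is a real $b$ with $|b|\le C$ and $\int_0^\pi b\varphi_NT\,d\theta=\int_0^\pi T\,d\theta$ for all such $T$. Since $\varphi_lY_N=\varphi_NY_l$, it follows that
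$$\int_{\mathbb S}(b\varphi_l)\,Y_NY_{l'}=\delta_{ll'}\qquad(l,l'\le N/L).$$

The product $Y_NY_{l'}$ has degrees in $[N/2,2N]$. We may therefore apply to $b\varphi_l$ a smooth spectral cutoff that equals $1$ on $[N/2,2N]$ and is supported in $[N/4,4N]$. Such cutoffs are uniformly bounded on $L^\infty(\mathbb S)$ [5, §2.6]. ∎

We fix this $L$ from now on.

**Lemma 3.** *For $\tau\in\mathbb N+\frac12$ there is a real right inverse $G_\tau$ of $\Delta$ on $\{\|g\|_\tau<\infty\}$, acting separately in each degree, such that with $\sigma=\tau+2$,*
$$\|G_\tau g\|_{\tau+2}\le\frac2\sigma\|g\|_\tau,\qquad\big|G_\tau g|_{\mathbb S}\big|_1\le\frac{C\sqrt{\log\sigma}}\sigma\|g\|_\tau,\qquad\|G_\tau g\|_{H^2(B)}\le C\sigma\|g\|_\tau .$$
*In degrees $l>\sigma$ it is the Dirichlet solution operator. In degrees $l<\sigma$ it satisfies $G_\tau\Delta\psi=\psi$ for smooth $\psi$ vanishing near the origin.*

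*Proof.* In degree $l$ we have $r^2\Delta=(r\partial_r+l+d-2)(r\partial_r-l)$. Put
$$y_l=r^{2-d-l}\int_0^rs^{l+d-1}g_l\,ds,\qquad u_l=r^l\int_{r_0}^rs^{-l-1}y_l\,ds,$$
where $r_0=0$ if $l<\sigma$ and $r_0=1$ if $l>\sigma$. Hardy's inequalities give $\|y_l\|_\sigma\le\sigma^{-1}\|g_l\|_\tau$ and $\|u_l\|_\sigma\le|\sigma-l|^{-1}\|y_l\|_\sigma$. For $l<\sigma$ we also have $|u_l(1)|\le(\sigma-l)^{-1/2}\|y_l\|_\sigma$, and Cauchy–Schwarz gives the trace bound. Finally, $G_\tau g=\sum u_lY_l$ is the Dirichlet solution plus the harmonic polynomial of degree $<\sigma$ with this trace. This gives the $H^2$ bound. ∎

### 2.3 The radial background

Let
$$\beta(z)=\prod_{s\ge1}\frac{L^s-z}{L^s+z},\qquad q_0=Q_\beta,\qquad\mu_l=\langle q_0e_l,e_l\rangle .$$
For real $x\ge L$, the product of all factors except the one with the nearest zero is bounded away from $0$. Thus $|\beta(x)|\asymp\operatorname{dist}(x,\{L^s\})/x$, and $\beta$ changes sign at each $L^s$.

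Put $K_j=L^{2(j+J)}$. For $j\ge0$ call $LK_j$ and $L^2K_j=K_{j+1}$ the *special degrees of level $j$*, and let $V_j$ be the span of the corresponding two functions $e_N$. All other degrees are *ordinary*.

Let $\mu_{l,k}=\sum_{k'+k''=k}\langle q_0W_{k'}e_l,W_{k''}e_l\rangle$. Then
$$\mu_{l,0}=\mu_l,\qquad\mu_{l,1}=-\frac{\mu_{l+1}}{2l+d+2},\qquad|\mu_{l,k}|\le\frac{|\mu_{l+k}|}{k!\,l^k}.$$
For large $J$, Lemma 1 therefore gives
$$|\mu_l|\ge c\,l\,a(l),\qquad|\mu_{l,k}|\le Cl^{-k}|\mu_l|\qquad(l>K_0\text{ ordinary}),\tag{4}$$
$$|\mu_N|\le C\eta4^{-N},\qquad|\mu_{N,1}|\asymp a(N),\qquad|\mu_{N,k}|\le CN^{1-k}a(N)\qquad(N\text{ special},\ k\geq1).\tag{5}$$

Let $\Theta$ be the diagonal bilinear form with $\Theta(e_N,e_N)=-\mu_{N,1}$ for special $N$, and zero in ordinary degrees. Its two entries on $V_j$ have opposite signs. Put $a_j=a(K_j)$. If $N$ and $N'$ are the degrees of level $j$ with positive and negative entry respectively, define
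$$x_j,\ y_j=\sqrt{a_j/2}\,\big(|\mu_{N,1}|^{-1/2}e_N\pm|\mu_{N',1}|^{-1/2}e_{N'}\big).$$
Then
$$\Theta(x_j,x_j)=\Theta(y_j,y_j)=0,\qquad\Theta(x_j,y_j)=a_j .$$
Also $\|x_j\|=\|y_j\|\le C_\epsilon K_j^\epsilon$, and $e_N,e_{N'}$ have bounded coefficients in the basis $x_j,y_j$.

Finally put
$$\alpha_j=(j+J)^{1/4},\qquad c_0=1,\qquad c_j=c_{j-1}/\alpha_j .$$

### 2.4 The linear model

Our unknown is a sequence $\rho=(\rho_j^D,\rho_j)_{j\ge0}$. Here $\rho^D_j$ is a zonal polynomial of degree $<\tau_j+2$, where $\tau_j=(K_j+1)/2$, and $\rho_j$ is a linear functional on the span of the $e_l$. Let $\|\rho\|_{\mathcal R}$ be the least $M$ such that, for all $j$,
$$K_j|\rho_j^D|_1+\|\rho_j(e_l)\|_{\ell^2(l\le K_j)}\le Mc_ja_jK_j^{-0.8},\tag{R1}$$
$$\big\|\rho_j(e_l)\big/\big(a(l)\,l^{0.1}\big)\big\|_{\ell^2(l>K_j,\ l\text{ ordinary})}\le Mc_j,\tag{R2}$$
$$|\rho_j(x_i)|,\ |\rho_j(y_i)|\le Mc_ja_iK_i^{-0.7}\qquad(i\ge j).\tag{R3}$$
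This defines a complex Banach space $\mathcal R$. **Assume from now on that $\|\rho\|_{\mathcal R}\le1$.**

We attach the following parameters to $\rho$.

* Harmonic functions $f_j=f_j^*+h_j$, where
$$f_j^*=c_jx_j+\sum_{i\ge j}g_{j,i}y_i,\qquad h_j=\sum_{l>K_j\text{ ordinary}}h_{j,l}e_l .$$
Coefficients outside these ranges, and all terms with $j<0$, are zero.
* A bilinear form $X(e_N,e_l)$, defined for $N$ special and $l$ arbitrary, and symmetric on special degrees. We set $X(y_j,y_i)=0$. For ordinary $l$ we set $X(y_j,e_l)=0$, and also $X(x_j,e_l)=0$ if $l>K_j$.
* A linear map $\phi$ from each $V_j$ to zonal polynomials, with $\phi(y_j)=0$.

The parameters are determined by $\mathcal L=-\rho$, where
$$\begin{aligned}
\mathcal L_j^D&=-c_j\phi(x_j),\\
\mathcal L_j(e_l)&=c_jX(x_j,e_l)+\mu_lh_{j,l}\qquad(l\text{ ordinary}),\\
\mathcal L_j(y_i)&=c_jX(x_j,y_i)-\delta_{i,j-1}c_ia_i,\\
\mathcal L_j(x_i)&=c_jX(x_j,x_i)+\alpha_ia_{i-1}g_{j,i-1}-a_ig_{j-1,i}.
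\end{aligned}$$
For $e\in V_j$ put
$$\mathsf m_K(e)=K_j|\phi(e)|_1+\sum_{l\le K}(l+1)^{-1/2}|X(e,e_l)|.$$

**Lemma 4.** *The system $\mathcal L=-\rho$ has a unique solution. It is affine in $\rho$, real for real $\rho$, and has the following properties.*

(a) $\sum_l l^{1.8}|h_{j,l}|^2\le Cc_j^2$, $\ |g_{j,i}|\lessapprox c_jK_i^{-0.7}$, *and* $\|f_j\|\lessapprox c_j$.

(b) *For $e\in\{x_j,y_j\}$,* $\ \mathsf m_{K_{j+1}}(e)\lessapprox a_jK_j^{-1/2}$ *and* $\mathsf m_{K_{j-1}}(e)\le Ca_jK_j^{-0.7}$.

(c) *Define $\mathcal M_j^D=\mathcal L^D_j$ and*
$$\mathcal M_j(e_l)=\mu_lh_{j,l}+X(f_j^*,e_l)-\Theta(f^*_{j-1},e_l).$$
*Then $\|\mathcal M-\mathcal L\|_{\mathcal R}\le CK_0^{-0.05}$.*

*Proof.* The first three equations determine $\phi$, $h$, the entries $X(x_j,e_l)$ for ordinary $l$, and
$$X(x_j,y_i)=\delta_{i,j-1}\alpha_ja_{j-1}-\rho_j(y_i)/c_j.\tag{6}$$
The bound on $h$ follows from (4) and (R2).

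Put $\gamma_{j,i}=c_ia_ig_{j,i}$ and $R_{j,i}=c_i\rho_j(x_i)$. The fourth equation becomes
$$c_ic_jX(x_j,x_i)+\gamma_{j,i-1}-\gamma_{j-1,i}=-R_{j,i}.$$
It defines a symmetric $X$ exactly when
$$(1+\delta_{ij})\gamma_{j,i}=\gamma_{j-1,i+1}+R_{i+1,j}-R_{j,i+1}\qquad(i\ge j\ge0).$$
This recursion determines $\gamma$ and gives
$$|\gamma_{j,i}|\le\sum_{s=0}^j\big(|R_{i+1+s,j-s}|+|R_{j-s,i+1+s}|\big).$$
Since $\alpha_j\geq1$ is increasing, $c_{j-s}c_{i+1+s}\le c_jc_i$. By (R1) and (R3) we get $|\gamma_{j,i}|\lessapprox c_ic_ja_iK_i^{-0.7}$, which proves (a).

For $l\le K_{j-1}$ we have $X(x_j,e_l)=-\rho_j(e_l)/c_j$. Hence $\mathsf m_{K_{j-1}}(x_j)\lessapprox a_jK_j^{-0.8}$ by (R1). For $y_j$ only special $l$ contribute. Each entry is at most $Ca_jK_j^{-0.7}$ by (6) and (R3), and the sum of $l^{-1/2}$ over special $l$ is bounded. This proves the second bound in (b). For the first, the additional special entries have $l\asymp K_j$ and size $\lessapprox a_j$, and the additional ordinary entries are controlled by (R1).

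By (6), $\mathcal M_j-\mathcal L_j$ vanishes on ordinary $e_l$ and on all $y_i$, and its value on $x_i$ is $-\sum_{k\ge j}g_{j,k}\rho_i(y_k)/c_i$. This is $\lessapprox c_ja_jK_j^{-1.4}$ for $i<j$, and $\lessapprox c_ja_iK_i^{-0.8}$ for $i\ge j$. This proves (c). ∎

### 2.5 The contrast

**Lemma 5.** *There is $\tilde q\in C^\infty(\mathbb R^d)$, supported in $\frac14\le r\le1$, affine in $\rho$ and real for real $\rho$, with the following properties.*

(a) $|\partial^\gamma\tilde q|\lessapprox t^{-|\gamma|}a(1/t)$ *for each $\gamma$.*

(b) *If $N$ is special, and $l$ is special or $l\le N/L$, then $\langle\tilde qe_N,e_l\rangle=X(e_N,e_l)+\delta_{lN}\,O(\eta4^{-N})$.*

(c) *For $e\in V_j$ we have $\Pi_{\le K_j}(\tilde qe)=\Delta\psi_e$, where $\psi_e\in C^\infty(\overline B)$ vanishes for $r\le\frac12$ and has trace $\phi(e)$. For $K\le K_j$,*
$$\int_0^1\|\Pi_{\le K}(\tilde qe)(r\,\cdot)\|_{L^2(\mathbb S)}\,dr\le C\,\mathsf m_K(e).$$

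*Proof.* Fix a smooth real $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $N$ of level $j$, let $\sum_{l\le N/L}\zeta_l(r)Y_l$ be the harmonic function on $r>0$ with
$$\zeta_l(1)=\phi(e_N)_l,\qquad\sqrt{2l+d}\,\big(\zeta_l'(1)-l\zeta_l(1)\big)=X(e_N,e_l).$$
Put $\Psi_N=\chi(K_jt)\sum\zeta_lY_l$. By Green's formula, $\langle\Delta\Psi_N,e_l\rangle=X(e_N,e_l)$ for $l\le N/L$.

Write $\Delta\Psi_N=\sum\sigma_{N,l}(r)Y_l$. Each $\sigma_{N,l}$ is supported in $1\le K_jt\le2$. Since $l\le LK_j$,
$$|\partial_r^k\sigma_{N,l}|\le C_kK_j^{1+k}\big(K_j|\phi(e_N)_l|+(l+1)^{-1/2}|X(e_N,e_l)|\big).\tag{7}$$
Define
$$q_N=\frac{r^{-N}}{\sqrt{2N+d}}\sum_{l\le N/L}\sigma_{N,l}(r)\,b_{N,l},\qquad q^\flat=\sum_{N\text{ special}}q_N .$$
Lemma 4(b), (7) and Bernstein's inequality on the sphere give $|\partial^\gamma q_N|\lessapprox K_j^{|\gamma|}a_j$. So $q^\flat$ satisfies (a).

The integral $\int_{\mathbb S}Y_lY_{l'}Y_{l''}$ vanishes when one degree exceeds the sum of the other two. Hence $\Pi_{\le N/L}(q_{N'}e_N)=0$ for $N'\ne N$, and Lemma 2 gives $\Pi_{\le N/L}(q^\flat e_N)=\Delta\Psi_N$. This proves (b) for $q^\flat$ when $l\ne N$. It also proves (c): for $l\le K_j$, the linear map from the data to $\sigma_{N,l}$ is the same for both degrees of level $j$, so (7) holds for every $e\in V_j$.

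Adding a radial function changes neither of these conclusions, and we use one to correct the diagonal. Put $\xi_N=X(e_N,e_N)-\langle q^\flat e_N,e_N\rangle$. Then $|\xi_N|\lessapprox a(N)$ by Lemma 4(b), (2) and (3). Let
$$H(z)=\sum_{N\text{ special}}\frac{\xi_N}{\omega(N)}\,\frac{\beta(z)}{\beta'(N)(z-N)}\Big(\frac{2N}{z+N}\Big)^3 .$$
We have $|\beta'(N)|\asymp1/N$ and $|\beta(z)/(z-N)|\le1/|z+N|$. The $N$-th term is therefore at most $C_\epsilon N^{\epsilon-2}\min(1,N/|z|)^4$, so $|H(z)|\lessapprox|z|^{-2}$. Also $\omega(N)H(N)=\xi_N$. Take $\tilde q=q^\flat+Q_H$. ∎

Set $q=q_0+\tilde q$. Then $\|q\|_{C^k}\le C_k\eta$ for each $k$. If $f$ is harmonic with degrees $>K\geq16$ and $\tau\le\frac34K+1$, then (2) and (3) give
$$\|q_0W_kf\|_{\tau+2k}\lessapprox\frac{\omega(K)\|f\|}{(K+1)_k},\qquad\|\tilde qW_kf\|_{\tau+2k}\lessapprox\frac{a(K)\|f\|}{(K+1)_k}.\tag{8}$$

### 2.6 Entire families of solutions

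For $i,k\ge0$ define recursively, starting from $U_{i,-1}=0$,
$$S_{i,k}=qW_kf_i+U_{i,k-1}+qU_{i,k-\nu},\qquad U_{i,k}=-G_{\tau_i+2k}S_{i,k}.\tag{9}$$
For $\nu=0$ the equation is implicit. It is solved by a Neumann series, because $qG_\tau$ has norm $O(1/\tau)$ with respect to $\|\cdot\|_\tau$.

Put $p_{i,k}=C_0^k/(K_i+1)_k$, where $C_0$ is a large constant. Lemma 3, (8) and induction on $k$ give
$$\|S_{i,k}\|_{\tau_i+2k}\lessapprox K_i^2\,c_ia_i\,p_{i,k}.\tag{10}$$
The same argument works with $H^4(\mathbb S)$ in place of $L^2(\mathbb S)$, at the cost of a further factor $K_i^4$. Indeed, $G_\tau$ commutes with $\Delta_{\mathbb S}$, and $q$ is a bounded multiplier on $H^4(\mathbb S)$. In the term $qW_kf_i$ each angular derivative costs a factor $C/t$, since $lr^{l/32}\le C/t$, and then (3) applies.

For large $J$, $k\ge1$ and $i=j-k\ge0$, we claim that
$$c_ia_ip_{i,k}\lessapprox L^{-4k}K_j^{-\min(k,3)}c_ja_j.\tag{11}$$
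Since $a_{s-1}/a_s=(s+J)^{o(1)}$, we have $c_{s-1}a_{s-1}\le(s+J)^{1/2}c_sa_s$. Hence
$$\frac{c_ia_ip_{i,k}}{c_ja_j}\le\prod_{s=1}^k\frac{C_0(i+J+s)^{1/2}}{K_i+s}.$$
Every factor is at most $C_0K_0^{-1/2}\le L^{-10}$. The first three are also $\lessapprox K_i^{-1}=L^{2k}K_j^{-1}$. This proves (11). Since $a_i\ge a_j$, it also holds with $a_i$ and $a_j$ deleted.

Define
$$w_j=\sum_{i+k=j}W_kf_i,\qquad u_j=\sum_{i+k=j}U_{i,k},\qquad v_j=w_j+u_{j-\nu}.$$
By Lemma 3, (10), (11) and the rapid decay of $a$,
$$\|u_j\|_{H^2}+\|\Delta_{\mathbb S}^2u_j\|\le Cc_jK_j^{-2},\qquad\|w_j\|+\|v_j\|\lessapprox c_j.\tag{12}$$
Since $c_j\le(j!)^{-1/4}$, the series $w=\sum\lambda^jw_j$ and $u=\sum\lambda^ju_j$ are entire, with values in $L^2$ and $H^2$ respectively. With $v=w+\lambda^\nu u$, the recursion (9) gives
$$(\Delta+\lambda)w=0,\qquad(\Delta+\lambda)u=-qv,\qquad(\Delta+\lambda+\lambda^\nu q)v=0.\tag{13}$$

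It remains to arrange that $u\in H_0^2(B)$. Define $\mathcal E_j^D=u_j|_{\mathbb S}$ and
$$\mathcal E_j(e_l)=\begin{cases}-\langle\Delta u_j,e_l\rangle,&l\le K_{j-2},\\[2pt]\sum_{k\ge0}\langle qv_{j-k},W_ke_l\rangle,&l>K_{j-2}.\end{cases}$$
The polynomial $\mathcal E_j^D$ has degree $<\tau_j+2$, because $\tau_i+2k\le\tau_{i+k}$.

**If $\mathcal E=0$, then $u(\lambda)\in H_0^2(B)$ for all $\lambda$.** Indeed, the traces of all $u_j$ then vanish. Let $n_{j,l}$ be the $Y_l$-coefficient of $\partial_ru_j|_{\mathbb S}$. By (13) and Green's formula, in both cases $\mathcal E_j(e_l)$ equals $-\sqrt{2l+d}\,n_{j,l}$ plus a linear combination of the $n_{j',l}$ with $j'<j$. By induction on $j$, all $n_{j,l}$ vanish.

### 2.7 The main estimate

**Proposition 6.** *For large $J$, $\ \|\mathcal E-\mathcal M\|_{\mathcal R}\le CK_0^{-0.05}$.*

*Proof.* **Step 1: the trace and the degrees $l\le K_{j-2}$.** For $k\le2$ define
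$$S^0_{i,k}=q_0W_kf_i+U^0_{i,k-1},\qquad U^0_{i,k}=-G_{\tau_i+2k}S^0_{i,k},\qquad U^0_{i,-1}=0 .$$
These functions have only degrees $>K_i$. For $i+k=j$ they therefore contribute neither to $\mathcal E^D_j$ nor to $\mathcal E_j(e_l)$ with $l\le K_{j-2}$.

On degrees $>K_i$, the operators $G_{\tau_i+2k}$ with $k\le2$ are unchanged if $\tau_i$ is replaced by $\tau_i+K_i/4$. So (8) gives $\|U^0_{i,k}\|_{\tau_i+K_i/4+2k+2}\lessapprox c_i\omega(K_i)$. By (3),
$$\|qU^0_{i,k-\nu}\|_{\tau_i+2k}\lessapprox c_i\omega(K_i)^2\le Cc_ia_iK_i^{-2}.$$
The differences $S'=S-S^0$ and $U'=U-U^0$ satisfy
$$S'_{i,k}=\tilde qW_kf_i+qU^0_{i,k-\nu}+U'_{i,k-1}+qU'_{i,k-\nu}.$$
Using (8), Lemma 3 and $\|h_j\|\le Cc_jK_j^{-0.9}$, we obtain
$$\|S'_{j,0}-\tilde qf_j^*\|_{\tau_j}\lessapprox c_ja_jK_j^{-0.9},\qquad\|S'_{i,k}\|_{\tau_i+2k}\lessapprox c_ia_ip_{i,k}\quad(k=1,2).\tag{14}$$

By Lemmas 3 and 5, the term $\tilde qf_j^*$ contributes exactly $\mathcal M_j^D$ and $\mathcal M_j(e_l)$. By Bessel's inequality and the trace bound in Lemma 3, any other summand $s$ of $S_{j-k,k}$ contributes at most $C_\epsilon K_j^\epsilon L^{2k}\|s\|_{\tau_{j-k}+2k}$ to the left side of (15) below. Use (14) for $k\le2$ and (10) for $k\ge3$, and sum by (11). The result is
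$$K_j|\mathcal E_j^D-\mathcal M_j^D|_1+\|(\mathcal E_j-\mathcal M_j)(e_l)\|_{\ell^2(l\le K_{j-2})}\lessapprox c_ja_jK_j^{-0.9}.\tag{15}$$

**Step 2: an expansion for $l>K_{j-2}$.** Put
$$z_j=v_j-f_j^*=h_j+\sum_{k\ge1}W_kf_{j-k}+u_{j-\nu}.$$
Lemma 4(a), (11), (12) and $c_{j-k}\le\alpha_j^kc_j$ give
$$\|z_j\|\lessapprox c_jK_j^{-0.9},\qquad\|\Pi_{>K}z_j\|\lessapprox c_jK^{-0.9}\quad(K\ge K_j),\tag{16}$$
$$\sup_{1/2\le r\le1}\|z_j(r\,\cdot)\|_{L^2(\mathbb S)}\le Cc_jK_j^{-1/3}.\tag{17}$$
For (17), use the bound $\sum(2l+d)|h_{j,l}|^2\le Cc_j^2K_j^{-0.8}$, the bound $\|W_kf_i(r\,\cdot)\|_{L^2(\mathbb S)}\le CK_i^{1/2}p_{i,k}\|f_i\|$ for $k\ge1$, and the trace theorem for $u_{j-\nu}$.

Splitting $q=q_0+\tilde q$ gives
$$\mathcal E_j(e_l)=\sum_{k\ge0}\mu_{l,k}\langle f_{j-k},e_l\rangle+\sum_{k\ge0}\langle q_0u_{j-\nu-k},W_ke_l\rangle+\sum_{k\ge1}\langle\tilde qv_{j-k},W_ke_l\rangle+\langle\tilde qv_j,e_l\rangle .$$
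We estimate the three sums in $\ell^2(l>K)$ for $K\ge K_{j-2}$. The sums over $k$ are dominated by geometric series of ratio $\alpha_j/K\lessapprox K^{-1}$.

* By (4), (5) and (R2), the first sum differs from $\mu_lh_{j,l}-\Theta(f^*_{j-1},e_l)$ by $\lessapprox c_ja(K)K^{-0.9}$.
* Since $q_0$ is radial, only $\Pi_{>K}u_{j-\nu-k}$ enters the second sum. By (8), (12) and duality, this sum is $\lessapprox c_j\omega(K)K^{-4}$.
* By (8) and duality, the third sum is $\lessapprox c_ja(K)K^{-1}$.

Thus
$$\mathcal E_j(e_l)=\mu_lh_{j,l}-\Theta(f^*_{j-1},e_l)+\langle\tilde qf_j^*,e_l\rangle+\langle\tilde qz_j,e_l\rangle+\varepsilon_{j,l},\tag{18}$$
where $\|\varepsilon_{j,l}\|_{\ell^2(l>K)}\lessapprox c_ja(K)K^{-0.9}$.

If $l\le K_j$ or $l$ is special, then by Lemma 5(b) the first three terms of (18) equal $\mathcal M_j(e_l)$. The exponentially small diagonal error is absorbed in $\varepsilon_{j,l}$.

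**Step 3: the three norms.**

*(R1).* By (8) and (16), $\|\langle\tilde qz_j,e_l\rangle\|_{\ell^2(l>K_{j-2})}\lessapprox c_ja_jK_j^{-0.9}$. Together with (15) and (18), this gives (R1) for $\mathcal E-\mathcal M$ with $M\lessapprox K_j^{-0.1}$.

*(R2).* For ordinary $l>K_j$ we have $(\mathcal E_j-\mathcal M_j)(e_l)=\langle\tilde qv_j,e_l\rangle+\varepsilon_{j,l}$. By (8), its $\ell^2(l>K)$ norm is $\lessapprox c_ja(K)$ for $K\ge K_j$. Summing over dyadic blocks gives (R2) with $M\lessapprox K_j^{-0.1}$.

*(R3).* Let $i\ge j$ and $e\in\{x_i,y_i\}$. By (8), (16) and (18), the contributions of $\varepsilon$ and of $\langle\tilde qe,\Pi_{>K_{i-1}}z_j\rangle$ are $\lessapprox c_ja_iK_i^{-0.9}$. For the remaining term, Lemma 5(c), (17) and the second bound in Lemma 4(b) give
$$|\langle\tilde qe,\Pi_{\le K_{i-1}}z_j\rangle|\le C\,\mathsf m_{K_{i-1}}(e)\,c_jK_j^{-1/3}\le CK_j^{-1/3}\,c_ja_iK_i^{-0.7}.$$
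No factor $K_i^\epsilon$ is lost in this last estimate. So (R3) holds with $M\le CK_0^{-0.05}$. ∎

### 2.8 Conclusion

Define $\Phi(\rho)=\mathcal E+\rho=\mathcal E-\mathcal L$. By Lemma 4(c) and Proposition 6, we can fix $J$ so that $\|\Phi\|_{\mathcal R}\le\frac18$ on the unit ball of $\mathcal R$.

Each coordinate of $\Phi$ is holomorphic along complex lines. Indeed, $q$ and the $f_j$ are affine in $\rho$, and (9) involves only products, fixed bounded operators and uniformly convergent Neumann series. By Cauchy's estimate, $\Phi$ has Lipschitz constant at most $\frac14$ on the ball of radius $\frac12$. It preserves real elements, so it has a real fixed point.

At this fixed point $\mathcal E=0$ and $q$ is real. By §2.6, the pair $(v(\lambda),w(\lambda))$ solves (1) for every $\lambda\in\mathbb C$.

The solution is never zero. We have $w(\lambda)=\sum_k\lambda^kW_kf(\lambda)$ with $f(\lambda)=\sum\lambda^jf_j$, and the $x_0$-coefficient of $f(\lambda)$ is identically $1$. In each degree, $\sum_k\lambda^kW_k$ is multiplication by a radial function equal to $1$ at the origin. Hence $w(\lambda)\ne0$.

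Finally, $\langle qx_1,y_0\rangle=X(x_1,y_0)\ne0$ for large $J$, by (6) and (R1). So $q\not\equiv0$. Since $\|q\|_{C^k}\le C_k\eta$ and $\eta$ is arbitrary, Theorem A follows. ∎

## 3. Proof of Theorem B

In this section $(\cdot,\cdot)$ and $\|\cdot\|$ are the inner product and norm of $L^2(\Omega)$. Following [14, 6], we use the unknowns $w$ and $u=\lambda^{-\nu}(v-w)$. We replace their coercivity assumption by a positive commutator estimate, in the spirit of Rellich's identity and of Mourre [12]. We use repeatedly that $(Pu,w)=(u,Pw)$ when $u\in H_0^m$ and $w,Pw\in L^2$.

A partition of unity gives a real vector field $Z\in C_c^\infty$ that is tangent to $\partial\Omega$, is supported where $q$ is $C^1$, and satisfies $Zq>0$ at the boundary zeros of $q$. For large $M$,
$$Zq+Mq^2\ge c>0\quad\text{near }\partial\Omega.\tag{19}$$
The flow $\varphi_s$ of $Z$ preserves $\Omega$. So $T_sf=|\det D\varphi_s|^{1/2}f\circ\varphi_s$ is a unitary group on $L^2(\Omega)$ that preserves $H_0^m$. Let $A$ be its generator. Then $s^{-1}[T_s,q]\to Zq$ strongly as $s\to0$, and for $u\in H_0^m$ and $|s|\le1$,
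$$\|[T_s,P]u\|\le C|s|\|u\|_{H^m},\qquad\|Au\|+\|A(qu)\|\le C\|u\|_{H^1}.$$
Fix also a continuous cutoff $\zeta\ge0$ that equals $1$ near $\partial\Omega$ and is supported where $q$ is $C^1$.

**Lemma 7.** *Let $\lambda,\gamma\in\mathbb R$, $u\in H_0^m$, $w,g\in L^2$ and $F\in D(A)$. Put $v=w+\gamma u$, and suppose $(P-\lambda)u=qv+F$ and $(P-\lambda)w=g$. Then, with $C$ independent of $\lambda$ and $\gamma$,*
$$\Big|\int(Zq)|v|^2\Big|\le C\big(\|u\|_{H^m}+\|AF\|\big)\big(\|v\|+\|w\|\big)+C\|u\|_{H^1}\big(\|g\|+|\gamma|\|F\|\big).$$

*Proof.* Put $P_1=P-\lambda-\gamma q$. Then $P_1u=qw+F$ and $P_1v=g+\gamma F$. Green's formula gives
$$(T_sqw,v)=(T_su,g+\gamma F)+([T_s,P]u,v)-\gamma([T_s,q]u,v)-(T_sF,v),$$
$$(qT_sw,v)=(g,T_{-s}u)+(w,[T_{-s},P]u)-(w,T_{-s}F).$$
Subtracting, we obtain
$$([T_s,q]v,v)=([T_s,P]u,v)-(w,[T_{-s},P]u)+R(s),$$
$$R(s)=(T_su,g+\gamma F)-(g,T_{-s}u)-(T_sF,v)+(w,T_{-s}F).$$
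Setting $s=0$ shows that $R(0)=0$. Divide by $s$ and let $s\to0$. ∎

Let
$$\mathcal X=\{(u,w)\in H_0^m\times L^2:\ Pw\in L^2,\ Pu-qw\in D(A)\},$$
a Hilbert space with the graph norm. Define $\mathcal T(\lambda):\mathcal X\to D(A)\times L^2$ by
$$\mathcal T(\lambda)(u,w)=\big((P-\lambda-\lambda^\nu q)u-qw,\ (P-\lambda)w\big).$$
This family of bounded operators is affine in $\lambda$. For $\lambda\ne0$, its kernel is isomorphic to the space of transmission eigenfunctions.

**Step 1: $\mathcal T(\lambda)$ has closed range and finite-dimensional kernel for every $\lambda\in\mathbb C$.** Otherwise there is a weakly null sequence of unit vectors $(u,w)\in\mathcal X$ with $\mathcal T(\lambda)(u,w)\to0$. We omit the sequence index.

By compactness, $u\to0$ in $H^{m-1}$, and so $F=Pu-qw\to0$ in $D(A)$. Also $Pw$ is bounded, so $w\to0$ in $L^2_{\rm loc}(\Omega)$ by interior regularity. For $\vartheta\in C^\infty(\mathbb R^d)$,
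$$\int\vartheta q|w|^2=(\vartheta u,Pw)-([P,\vartheta]u,w)-(\vartheta F,w)\to0 .$$
By uniform approximation we may take $\vartheta=\zeta q$. Hence $\|qw\|\to0$, and therefore $\|u\|_{H^m}\to0$. Lemma 7, with its parameters $\lambda$ and $\gamma$ both zero, gives $\int(Zq)|w|^2\to0$. By (19), $w\to0$ in $L^2$. Thus $(u,w)\to0$ in $\mathcal X$, a contradiction.

**Step 2: $\mathcal T(-\tau)$ is injective for large $\tau>0$.** Let $(u,w)$ be in the kernel and put $v=w+(-\tau)^\nu u$. Testing the first equation against $u$ and using ellipticity gives
$$\tau\|u\|+\|u\|_{H^m}\le C\|qw\|.\tag{20}$$
If the claim fails, we can therefore take $\|w\|=1$ along a sequence $\tau\to\infty$. Then $v$ and $\tau u$ are bounded in $L^2$, and $u\to0$ in $H^{m-1}$.

For $\chi\in C_c^\infty(\Omega)$, the distribution $(P+\tau)(\chi w)=[P,\chi]w$ is bounded in $H^{1-m}(\mathbb R^d)$. The Fourier transform gives $\|\chi w\|\le C\tau^{-1/m}$, so $w\to0$ in $L^2_{\rm loc}$. Moreover, for smooth $\vartheta$,
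$$(\vartheta qv,w)=(\vartheta(P+\tau)u,w)=-([P,\vartheta]u,w)\to0.\tag{21}$$

We claim that $\|qw\|\to0$. For $\nu=0$ this follows from (21) as in Step 1, because $v-w\to0$.

For $\nu=1$ we have $v=w-\tau u$, $(P+\tau)u=qv$ and $(P+\tau(1+q))u=qw$. Let $\chi\in C^\infty(\mathbb R^d)$ be real. Testing these two equations against $\chi^2\tau u$ gives
$$\operatorname{Re}(\chi^2qv,\tau u)\ge\tfrac12\|\chi\tau u\|^2+o(1),\qquad\operatorname{Re}(\chi^2qw,\tau u)\ge o(1).$$
Combining these with (21), we obtain
$$\int\chi^2q|v|^2+\tfrac12\|\chi\tau u\|^2\le o(1),\qquad\int\chi^2q|w|^2\ge o(1).$$
By approximation, both hold for continuous $\chi$. Write $q=q_+-q_-$. Take $\chi^2=\zeta q_+$ in the first inequality and $\chi^2=\zeta q_-$ in the second. This gives $\int\zeta q_\pm^2|w|^2\to0$ and proves the claim.

By (20), $\|u\|_{H^m}\to0$ and $\|v-w\|\to0$. Lemma 7 with $F=g=0$ gives $\int(Zq)|w|^2\to0$. Then (19) gives $\|w\|\to0$, a contradiction.

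**Step 3.** If $T$ is semi-Fredholm and $S$ is bounded, then $\dim\ker(T+zS)$ is constant for all small $z\ne0$ [9, Theorem IV.5.31]. By Step 1, $\dim\ker\mathcal T(\lambda)$ is therefore constant in a punctured neighbourhood of each point of $\mathbb C$. Since $\mathbb C$ is connected, this constant is the same at all points. By Step 2 it is zero. Theorem B follows. ∎

## 4. Proof of Theorem C

For $j\geq0$ choose smooth functions $0\le\chi_j\le1$, not identically zero, supported in $(1-2^{-j-1},1-2^{-j-2})$. Consider
$$q_s=\tfrac12\chi_0(r)+\sum_{j\ge1}s_j\epsilon_j\chi_j(r),\qquad s\in[-1,1]^{\mathbb N}.$$
We require $0<\epsilon_j\le2^{-j}/(1+\|\chi_j\|_{C^j})$, so that $q_s$ is smooth and $|q_s|\le\frac12$.

For radial $q$, the regular solution of the first equation in (1) in degree $l$ is $r^l\varphi_l(r;q)Y_l$, where
$$\varphi_l(r;q)=1-\int_0^rx^{1-d-2l}\int_0^xy^{2l+d-1}\big(\lambda+\lambda^\nu q(y)\big)\varphi_l(y;q)\,dy\,dx .$$
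For fixed $\lambda$, therefore, $\varphi_l=1+O(1/l)$ on $[0,1]$, uniformly for $|q|\le1$.

Take $\lambda=k_j^2$ and a degree $l_j$. The Wronskian at $r=1$ of the perturbed and free radial solutions is a nonzero multiple of
$$F_j(s)=\int_0^1q_s(r)\,\varphi_{l_j}(r;q_s)\,\varphi_{l_j}(r;0)\,r^{2l_j+d-1}dr .$$
If $F_j(s)=0$, the two solutions are proportional for $r\ge1$. Then the Herglotz wave $r^{1-d/2}J_{l_j+d/2-1}(k_jr)Y_{l_j}$ is not scattered.

We choose $\epsilon_1,l_1,\epsilon_2,l_2,\dots$ in this order, and write $I_j=\epsilon_j\int\chi_jr^{2l_j+d-1}dr$.

* Take $l_j$ so large that the product of the two functions $\varphi_{l_j}$ lies in $[\frac12,2]$, and that the shells with $i<j$ contribute at most $I_j/10$ to $\int|q_s|r^{2l_j+d-1}dr$. This is possible because those shells lie at smaller radii.
* For all $i>j$, require $\epsilon_i\le2^{-i}I_j/10$.

Then $s_jF_j(s)\ge\frac12I_j-\frac25I_j>0$ whenever $s_j=\pm1$. Each $F_j$ is continuous in the product topology. By the Poincaré–Miranda theorem, $F_1,\dots,F_n$ have a common zero for every $n$. By compactness of $[-1,1]^{\mathbb N}$, all the $F_j$ have a common zero $s$. The contrast $q_s$ proves Theorem C. ∎

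## References

1. A.-S. Bonnet-Ben Dhia, L. Chesnel, *Strongly oscillating singularities for the interior transmission eigenvalue problem*, Inverse Problems 29 (2013).
2. F. Cakoni, M. S. Vogelius, *Transmission eigenvalues and non-scattering*, arXiv:2602.06250.
3. L. Chesnel, *Bilaplacians problems with a sign-changing coefficient*, arXiv:1309.2891.
4. D. Colton, A. Kirsch, L. Päivärinta, *Far-field patterns for acoustic waves in an inhomogeneous medium*, SIAM J. Math. Anal. 20 (1989).
5. F. Dai, Y. Xu, *Approximation Theory and Harmonic Analysis on Spheres and Balls*, Springer, 2013.
6. A. García, E. V. Vesalainen, M. Zubeldia, *Discreteness of transmission eigenvalues for higher-order main terms and perturbations*, arXiv preprint, December 2015.
7. P. G. Grinevich, R. G. Novikov, *Transmission eigenvalues for multipoint scatterers*, arXiv:2108.08361.
8. M. Hitrik, K. Krupchyk, P. Ola, L. Päivärinta, *Transmission eigenvalues for operators with constant coefficients*, SIAM J. Math. Anal. 42 (2010).
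9. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
10. A. Kirsch, *A note on Sylvester's proof of discreteness of interior transmission eigenvalues*, C. R. Math. Acad. Sci. Paris 354 (2016), 377–382.
11. H.-M. Nguyen, Q.-H. Nguyen, *Discreteness of interior transmission eigenvalues revisited*, arXiv:1610.06961.
12. E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Comm. Math. Phys. 78 (1981).
13. V. Serov, J. Sylvester, *Transmission eigenvalues for degenerate and singular cases*, Inverse Problems 28 (2012).
14. J. Sylvester, *Discreteness of transmission eigenvalues via upper triangular compact operators*, SIAM J. Math. Anal. 44 (2012); arXiv:1104.4336.
15. G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.
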